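\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\calX}{\mathcal X}
\newcommand{\calA}{\mathcal A}
\newcommand{\calP}{\mathcal P}
\newcommand{\Sch}{\mathscr S}
\newcommand{\wZ}{\widehat Z}
\newcommand{\wT}{\widehat\Theta}
\newcommand{\wdeg}{\widehat{\deg}}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Hom}{Hom}
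\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Arithmetic doubling in odd rank]{N\'eron--Tate heights and arithmetic
doubling for definite unitary groups of odd rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 11F27, 11F67, 14G40}

\begin{abstract}
We prove an arithmetic doubling identity and a Gross--Zagier formula for
totally definite unitary groups of every odd rank $m\geq3$, attached to
an unramified CM extension. The cycles are products of $m$ Poincar\'e
divisors on $X\times B^m$, where $X$ is a compact ball quotient of
dimension $m-1$ and $B$ is a CM abelian variety. Their Beilinson--Bloch
heights are central derivatives of standard $L$-functions. In particular,
a simple central zero produces a nonzero homologically trivial class in
the Chow group, as the Beilinson--Bloch conjecture predicts.

The geometric step evaluates Kudla's series of arithmetic special
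divisors at a CM point. The value is the pullback of the Poincar\'e
bundle, with its canonical metric, under a pair of maps from $X$ to a CM
abelian variety. No modularity statement for cycles of codimension
greater than one is used.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An arithmetic doubling identity computes the height pairing of two values
of a cycle-valued theta kernel. The answer is the derivative of a Siegel
Eisenstein series, restricted to two copies of a smaller group. Pairing
the identity with an automorphic form gives a formula of Gross--Zagier
type \cite{GZ}. Kudla--Rapoport--Yang carried this out on Shimura curves
\cite{KRY}, and Du has obtained the identity on $X_0(N)$ for every $N$
\cite{Du1}. In higher rank, this is one of the few methods that produce
the cycles predicted by Beilinson and Bloch.

Kudla's generating series in codimension $r$ lives on $\U(r,r)$, which
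ties the method to even rank. For a definite group of odd rank there are
two obstacles. Automorphic forms on a definite group have no Fourier
expansion. Moreover, the ball quotient of odd rank has even dimension, so
none of its Chow groups is paired with itself by the height. We construct
a theta kernel for these groups out of morphisms to a CM abelian variety,
and we prove its doubling identity.

\subsection*{The main identity}
Let $E$ be a CM field, Galois over $\Q$, with maximal real subfield $F$.
We assume throughout that
\begin{equation}\label{eq:hyp}
 E/F\text{ is unramified at all finite places and split above }2.
\end{equation}
Let $\eta$ be the quadratic character of $E/F$. Let $\Sigma$ be the set of
places of $F$ above the rational primes that split completely in $E$, and
let $\A_\Sigma$ be the ring of adeles at these places. Fix an odd integer
$m\geq3$ and the totally definite $F$-group
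\[
 G=\{g\in\operatorname{Res}_{E/F}\GL_m:{}^t\bar g\,g=1\}.
\]
Fix a Hecke character $\chi$ of $E$, unramified outside $\Sigma$, such that
$\chi|_{\A_F^\times}=\eta$ and $\chi_v(z)=(z/|z|)^{\pm m}$ at every
infinite place.

These data determine a totally positive hermitian space $\V$ of rank $m$
over $\A_E$. It is incoherent for exactly half of the choices of signs in
$\chi_\infty$, namely when the $L$-functions below have root number $-1$
(Lemma~\ref{lem:sign}). We assume that this is the case. The Shimura
varieties $X_K$ of $\U(\V)$ are then smooth and projective over $E$, of
dimension $m-1$.

Let $\omega_1$ be the finite adelic Weil representation of
$\U(1)\times\U(\V)$. A vector $\phi\in\omega_1$ defines a theta one-form
on $X_K$, for small $K$. This form is the differential of a complex linear
combination $a(\phi)$ of morphisms from $X_K$ to a fixed CM abelian
variety $A$ over $E$. Let $B$ be the dual of $A$, and let $\calP$ be the
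Poincar\'e bundle on $A\times B$. The Weil representation of
$G\times\U(\V)$ is $\omega=\omega_1^{\otimes m}$. Our theta kernel is the
linear map on $\omega$ given by
\begin{equation}\label{eq:cycle}
 c(\phi_1\otimes\dots\otimes\phi_m)
   =\prod_{i=1}^m\bigl(a(\phi_i)\times\operatorname{pr}_i\bigr)^*c_1(\calP)
   \ \in\ \CH^m(X_K\times B^m)_\C .
\end{equation}

Let $\omega^\natural\subset\omega$ be the space of vectors whose component
at each finite place outside $\Sigma$ is the lattice vector. Fix two places
$w_1,w_2\in\Sigma$ of different residue characteristics. At such a place
$\omega_w=\Sch(M_m(F_w))$. Let $\omega^{\rm reg}\subset\omega^\natural$ be
the subspace obtained by requiring, at $w_1$ and at $w_2$, that the
function and its Fourier transform both be supported in $\GL_m(F_w)$. It
is stable under $G(\A_\Sigma)$.

We write $\langle\ ,\ \rangle$ for the sesquilinear Beilinson--Bloch
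pairing \eqref{eq:pairing}, formed with a polarization of $B$. A pair
$\phi,\phi'$ determines an incoherent Siegel Eisenstein series
$E(h,s,\Phi_{\phi,\phi'})$ on $\U(m,m)$. Let $i:G\times G\to\U(m,m)$ be the
doubling embedding.

\begin{theorem}[Arithmetic doubling in odd rank]\label{thm:doubling}
For $\phi\in\omega^\natural$, the cycle $c(\phi)$ is homologically trivial
and its height is defined unconditionally. There is a constant $C\ne0$
such that, for all $\phi,\phi'\in\omega^{\rm reg}$ and
$g,g'\in G(\A_\Sigma)$,
\begin{equation}\label{eq:doubling}
 \bigl\langle c(g\phi),c(g'\phi')\bigr\rangle
  =C\,\chi(\det g')^{-1}
   \left.\partial_sE\bigl(i(g,g'),s,\Phi_{\phi,\phi'}\bigr)\right|_{s=0}.
\end{equation}
\end{theorem}

The proof is completed in Section~\ref{subsec:proof-doubling}. It has three
steps. Integration over $B^m$ turns the left side into an intersection
number of $m$ N\'eron--Tate classes on $X_K$. Each of these classes is then
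identified with a CM value of the arithmetic theta series. Finally, the
arithmetic Siegel--Weil formula evaluates the product of the $m$ series.

\subsection*{The height formula and its consequences}
Let $\sigma$ be an automorphic representation of $G$ which is trivial at
infinity, tempered at every finite place, and $G(\mathcal O_v)$-spherical
outside $\Sigma$. Its ramification in $\Sigma$ is arbitrary. Let
$L(s,\sigma\times\chi)$ be the finite part of the standard $L$-function,
which has degree $m$ over $E$ and center $1/2$.

Take $\phi\in\omega^{\rm reg}$ and $f\in\sigma$, with $f$ spherical outside
$\Sigma$. Choose a compact open subgroup $K_G$, equal to $G(\mathcal O_v)$
outside $\Sigma$, that fixes both. The finite set
$G(F)\backslash G(\A_f)/K_G$ has representatives $g_j\in G(\A_\Sigma)$.
Define the arithmetic theta lift by
\[
 \widehat\theta(f,\phi)
  =\sum_j\vol\bigl(G(F)\backslash G(F)g_jK_G\bigr)f(g_j)\,c(g_j\phi).
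\]
Put $b(s)=\prod_{j=1}^mL(2s+j,\eta^j)$, and for factorizable data put
\[
 Z_v^\natural=\frac{b_v(0)}{L_v(\frac12,\sigma\times\chi)}
   \int_{G(F_v)}(g\phi_v,\phi_v')\,(gf_v,f_v')\,dg .
\]
This factor is $1$ for almost all finite $v$.

\begin{theorem}[The arithmetic inner product formula]\label{thm:inner}
One has $L(\frac12,\sigma\times\chi)=0$. For factorizable $f,f'$ as above
and factorizable $\phi,\phi'\in\omega^{\rm reg}$,
\begin{equation}\label{eq:inner}
 \bigl\langle\widehat\theta(f,\phi),\widehat\theta(f',\phi')\bigr\rangle
   =C\,\frac{L'(\frac12,\sigma\times\chi)}{b(0)}
      \prod_{v<\infty}Z_v^\natural .
\end{equation}
This holds for every choice of representatives. The constant $C$ is that
of Theorem~\ref{thm:doubling}; it does not depend on $\sigma$, $w_1$,
$w_2$, or the test vectors.
\end{theorem}

The local theta lifts of $\sigma$ define a maximal ideal
$\mathfrak m_\sigma$ in the spherical Hecke algebra of $\U(\V)$ at almost
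all places of $\Sigma$.

\begin{corollary}[Cycles from simple central zeros]\label{cor:BB}
If $L'(\frac12,\sigma\times\chi)\ne0$, then for suitable $w_1,w_2$ some
lift $\widehat\theta(f,\phi)$ has nonzero height. For small $K$, the group
of homologically trivial classes over $E$ satisfies
\[
 \bigl(\CH^m(X_K\times B^m)^0_\C\bigr)_{\mathfrak m_\sigma}\ne0 .
\]
\end{corollary}

Both statements are proved in Section~\ref{subsec:spectral}. They apply to
every even symmetric power $\operatorname{Sym}^{m-1}$ of a non-CM elliptic
curve over $\Q$, twisted by $\chi$. Indeed, take for $E$ the compositum of
two imaginary quadratic fields of coprime discriminants, in both of which
$2$ and the bad primes split. The symmetric power is automorphic
\cite{NT}, and its base change to $E$ descends to $G$ \cite{Lab}.

\subsection*{The arithmetic theta series at a CM point}
Let $\widehat\phi(\tau,\Phi)=\sum_t\wZ(t,y,\Phi)q^t$ be Kudla's series of
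arithmetic special divisors, where $\Phi\in\Sch(\V_f)$. The torus
$\U(1)\times\U(1)\subset\U(1,1)$ fixes a CM point $\tau_0$, and doubling
identifies $\Sch(\V_f)$ with $\omega_1\otimes\overline\omega_1$. Define a
linear map $\wT$ on this space by
\begin{equation}\label{eq:Theta}
 \wT(\Phi_{\phi,\phi'})
  =\bigl(a(\phi),\lambda\circ\overline{a(\phi')}\bigr)^*\widehat{\calP}.
\end{equation}
Here $\lambda:A\to B$ is a polarization and $\widehat\calP$ carries its
canonical metric. The height of an algebraic point $x$ for
\eqref{eq:Theta} is the N\'eron--Tate pairing of $a(\phi)(x)$ and
$a(\phi')(x)$.

\begin{theorem}[The CM value]\label{thm:CM}
There are a constant $\kappa\ne0$ and a holomorphic theta series
$\vartheta$, with $\vartheta(\tau_0)\ne0$, having the following property.
Let $\Phi\in\Sch(\V_f)$ be the lattice function outside $\Sigma$, and
suppose that $\Phi(x)=0$ whenever $x_{w_1}=0$ or $x_{w_2}=0$. Then the
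Fourier series of $\vartheta(\tau)\widehat\phi(\tau,\Phi)$ converges
absolutely at $\tau_0$ in the arithmetic Picard group of the integral
model, and its sum is
\[
 \kappa\,\vartheta(\tau_0)\,\wT(\Phi).
\]
\end{theorem}

The proof is in Section~\ref{subsec:descent}. The factor $\vartheta$ serves
only to sum the series, and it cancels in Theorem~\ref{thm:doubling}.

\subsection*{Relation to earlier inner product formulas}
Liu proved the arithmetic inner product formula for $\U(1,1)$
\cite{Liu1}. Li and Liu proved it for $\U(r,r)$ under local hypotheses and
the modularity of Kudla's series, and obtained the nonvanishing of Chow
groups without that modularity \cite{LL1,LL2}. Du has given a version on
Kuga--Sato varieties \cite{Du2}. In the work of Li and Liu, an
$L$-function of odd degree can occur only as a factor of an endoscopic one
of even degree. The cycles then lie on a larger Shimura variety, and the
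central value of the other factor enters the formula.

The idea of using the Albanese variety to reach odd rank is due to Liu. He
proposed a mixed arithmetic theta lifting for groups of signature
$(r+1,r)$, with one factor $A$, and conjectured an inner product formula
for it \cite{Liu3}. We treat the definite group, use $m$ such factors, and
do not use special cycles in the definition of the lift. To our knowledge,
\eqref{eq:inner} is the first inner product formula proved for unitary
groups of arbitrary odd rank.

The description of the Albanese variety goes back to Shimura \cite{Shi}
and Murty--Ramakrishnan \cite{MR}; we use Liu's form of it \cite{Liu2}. In
cohomology, Theorem~\ref{thm:CM} reduces to the known factorization of the
Kudla--Millson form \cite{KM,BMM}. What is added here is the equality of
line bundles, of their extensions to all finite places, and of their
metrics. For other normalizations of arithmetic special divisors on these
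varieties, see \cite{Qiu}.

The deepest input is the arithmetic Siegel--Weil formula of Li--Zhang
\cite{LZ}, whose archimedean part is due to Liu \cite{Liu1} and
Garcia--Sankaran \cite{GS}. Three devices are borrowed. Passing to a larger
space and dividing by a theta series comes from Borcherds \cite{Bor} and
Yuan--Zhang--Zhang \cite{YZZ}. Regular support at two split places is used
as in \cite{Liu1,LL1}. Computing a Beilinson--Bloch height through
Poincar\'e bundles follows Zhang's treatment of the Gross--Schoen cycle
\cite{Zha}.

\subsection*{Organization}
Section~\ref{sec:data} sets up the hermitian spaces and states the results
on integral models and Eisenstein series that we quote.
Section~\ref{sec:cycles} constructs the cycles and reduces their heights to
intersection numbers on $X_K$. Section~\ref{sec:CM} evaluates the
arithmetic theta series at $\tau_0$. Section~\ref{sec:doubling} proves the
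doubling identity and the height formula.

\section{The hermitian spaces and the arithmetic input}\label{sec:data}

\subsection{Weil representations and the root number}
Let $\psi$ be the standard character of $\A_F/F$, and let $\mathfrak d$ be
the different of $F$. By \eqref{eq:hyp}, the product formula for
$\eta(-1)$ shows that $d=[F:\Q]$ is even.

For $\delta\in E^\times$ of trace zero, let $W_1$ be the skew-hermitian
line with a basis vector of norm $\delta$. Put $W=W_1^m$, so that
$\U(W)=G$. For a hermitian space $V$, we split the Weil representation of
$V\otimes W_1$ as in \cite{HKS,Liu2}. Over $\U(W_1)$ we use $\chi$ if $V$
has odd rank, and the trivial character otherwise. Over $\U(V)$ we use a
Hecke character $\mu$ with $\mu|_{\A_F^\times}=\eta$.

Let $V$ be positive definite at a real place $v$. If $V$ has rank $m$,
then $\U(W_1)$ fixes the vacuum vector of the Fock model for exactly one
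sign of $\delta/\sqrt{-1}$ at $v$. Choose $\delta$ with these signs. Then
$G(F_\infty)$ fixes the vacuum for $V\otimes W$. In any rank, $\U(V)$ fixes
the vacuum for exactly one of the two characters $\mu_v=(z/|z|)^{\pm1}$.
Choose $\mu$ with these components, unramified outside $\Sigma$.

Such a $\mu$ exists. Prescribe it on $\A_F^\times E_\infty^\times U$, where
$U\subset\widehat{\mathcal O}_E^\times$ is small at one place of $\Sigma$
and maximal elsewhere. If $\alpha\in E^\times$ lies in this group, then
$\alpha/\bar\alpha$ is a root of unity close to $1$, so $\alpha\in F$. The
prescription therefore extends to the idele class group. The same argument
shows that all signs in $\chi_\infty$ occur.

Call a lattice $\Lambda_v$ \emph{modular} if
$\Lambda_v=\delta\mathfrak d^{-1}\Lambda_v^\vee$, where $\Lambda_v^\vee$ is
the hermitian dual. Let $\V$ be the totally positive hermitian space of
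rank $m$ over $\A_E$ having a modular lattice $\Lambda_v$ at every finite
place.

\begin{lemma}[The sign]\label{lem:sign}
Put $e=\sum_{v\ \mathrm{inert}}v(\delta\mathfrak d)$. The space $\V$ is
incoherent if and only if $e$ is odd. Every $\sigma$ as in the introduction
has $\varepsilon(\frac12,\sigma\times\chi)=(-1)^e$. Changing one sign in
$\chi_\infty$ changes the parity of $e$.
\end{lemma}
\begin{proof}
One has $\prod_v\eta_v(\det\V_v)=(-1)^{me}=(-1)^e$. Compute the root number
with the character $x\mapsto\psi(\operatorname{Tr}_{E/F}\delta x)$. The two
places above a split place contribute inverse factors. At an inert place
the representation is unramified and conjugate symplectic of odd degree.
Its determinant takes a uniformizer to $-1$, so it contributes
$(-1)^{v(\delta\mathfrak d)}$. By the choice of $\delta$, all infinite
places contribute the same sign, and $d$ is even. Finally, changing one
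sign multiplies $\delta$ by an element of $F$ which is negative at exactly
one place. The product formula for $\eta$ gives the last assertion.
\end{proof}

Let $V'=E^2$ with the standard positive form. Since its rank is even, it
has modular lattices $\Lambda'_v$ at all finite places. Put
$\V^+=\V\oplus V'_{\A}$, with lattices $\Lambda_v\oplus\Lambda'_v$. This
space is incoherent of odd rank $m+2\geq5$. The constructions involving
only $W_1$ apply to both $\V$ and $\V^+$. In them we write $n$ for the
rank, and a superscript $+$ refers to $\V^+$.

\subsection{The doubling map}
Let $b_+,b_-$ be the basis vectors of $W_1$ and of its negative $W_1^-$.
Choose $\xi\in\mathcal O_E$ of trace one. The vectors
\[
 b_++b_-,\qquad \delta^{-1}(\xi b_+-\bar\xi b_-)
\]
are isotropic and identify $\U(W_1\oplus W_1^-)$ with $\U(1,1)$. At
infinity, $\U(W_1)\times\U(W_1^-)$ is the stabilizer of a point
$\tau_0=x_0+\sqrt{-1}\,y_0\in\mathbb H^d$. Similarly
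$i(G\times G)(F_\infty)$ is the stabilizer of $\tau_01_m$ in the hermitian
half-space.

Passing to the Schr\"odinger model gives an isomorphism
\begin{equation}\label{eq:Wigner}
 \omega_1\otimes\overline\omega_1\xrightarrow{\ \sim\ }\Sch(\V_f),
 \qquad\phi\otimes\overline{\phi'}\longmapsto\Phi_{\phi,\phi'} .
\end{equation}
We use the same notation for its tensor power
$\omega\otimes\overline\omega\simeq\Sch(\V_f^m)$. The following properties
are standard \cite{Li,HKS}. Up to a phase and a rescaling of $x$, the value
$\Phi_{\phi,\phi'}(x)$ is the matrix coefficient of $\phi,\phi'$ for the
Heisenberg operator attached to $x$. In particular
$\Phi_{\phi,\phi'}(0)=(\phi,\phi')$. The map is $\U(\V_f)$-equivariant, and
\begin{equation}\label{eq:equiv}
 i(g,g')\,\Phi_{\phi,\phi'}=\chi(\det g')\,\Phi_{g\phi,g'\phi'} .
\end{equation}
For a coherent space, its adelic version carries the product of the theta
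distribution and its conjugate to summation over rational points.

The lattice $\delta^{-1}\Lambda_v\otimes b_+$ is self-dual for $\psi_v$.
Its \emph{lattice vector} $\phi_v^0$ satisfies
$\Phi_{\phi_v^0,\phi_v^0}=1_{\Lambda_v}$. A superscript $\natural$ will
always mean that the components outside $\Sigma$ are these lattice vectors
or lattice functions.

\subsection{Integral models and special divisors}
We use levels $K=\prod K_v$ of the following form. For a finite set
$S\subset\Sigma$, consisting of all places above some rational primes,
$K_v$ is a principal congruence subgroup for $v\in S$. Elsewhere it is the
stabilizer of $\Lambda_v$. The set $S$ contains $w_1$, $w_2$ and the
ramification of $\mu$, and the congruence subgroups are as deep as needed.
Since $d>1$, the variety $X_K$ is projective. We need three known facts.

\begin{enumerate}
\item[(M1)] Over a finite extension $k$ of $E$, independent of $K$, the
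variety $X_K$ has a regular projective flat model $\calX_K$. It is smooth
outside $S$ and has Drinfeld level at $S$
\cite{RSZ1,RSZ2}, \cite[Section~14]{LZ}. The stabilizer of the lattice acts
on it. The inclusion $\V\subset\V^+$ induces a morphism
$j:\calX_K\to\calX^+_{K^+}$ at corresponding levels.
\item[(M2)] A point of characteristic $p$ on the closure of a special
divisor carries a special quasi-homomorphism whose prime-to-$p$
realization lies in the support of the weight function. The generic point
of a component of a fiber carries no nonzero special quasi-homomorphism.
This follows from \cite[Proposition~3.5]{KR1} at inert places and from
Serre--Tate theory at split places. In particular, the Kudla--Rapoport
divisors are the closures of their generic fibers.
\item[(M3)] An element of $\SU(\V_w)$ stabilizing $\Lambda_w$ fixes each
geometric connected component of $X_K$. It also fixes each irreducible
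component of every fiber of characteristic prime to $w$. For the generic
fiber and the smooth fibers this is strong approximation. At Drinfeld
level it is the irreducibility of the ordinary Igusa tower \cite{Hid,KS}.
\end{enumerate}
The references take the lattice to be self-dual at inert places. Above any
one rational prime, this is achieved by multiplying the hermitian form by a
totally positive element of $F$. That operation leaves $X_K$ unchanged and
only relabels the special divisors.

Let $\Phi\in\Sch(\V_f)^\natural$ be $K$-invariant with $\Phi(0)=0$. For
$t\in F$ and $y\in\mathbb R_{>0}^d$, let $\wZ(t,y,\Phi)$ be the closure of
Kudla's weighted divisor $Z(t,\Phi)$, equipped with Kudla's Green function
\cite{Liu1}. The divisor is zero unless $t$ is totally positive. Put
$q^t=\exp(2\pi\sqrt{-1}\operatorname{Tr}t\tau)$, and write $q_0^t$ for its
value at $\tau_0$. The curvature of $\wZ(t,y,\Phi)q^t$ is the $t$-th
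Fourier term of the Kudla--Millson theta form.

These classes lie in $\widehat\Pic(\calX_K)_\C$, the group of arithmetic
divisor classes with complex coefficients. We say that a series in this
group \emph{converges absolutely} if it is the sum of an absolutely
convergent series in a finite-dimensional subspace and a series of classes
$(0,u)$ converging absolutely in $C^\infty$. Intersection numbers of such
series may be expanded term by term. Arithmetic degrees are divided by
$[k:E]$. After multiplication by $\vol(K)$ they do not depend on $K$.

\subsection{The arithmetic Siegel--Weil formula}
For $\Phi\in\Sch(\V_f^m)^\natural$, form a section of the degenerate
principal series $I(s,\chi)$ of $\U(m,m)$ as follows. At infinity take the
section of scalar weight $m$ for the stabilizer of $\tau_01_m$, with value
one at the identity. At a finite $v\notin\Sigma$ take the normalized
spherical section for the lattice
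$(\mathcal O_Eb_+\oplus\mathcal O_Eb_-)^m$. In $\Sigma$ take a holomorphic
section whose value at $s=0$ is $h\mapsto(h\Phi)(0)$, spherical almost
everywhere. Let $E(h,s,\Phi)$ be the Eisenstein series, and let
$E(\tau,s,\Phi)=\sum_TE_T(\tau,s,\Phi)$ be its classical form.

Since $\V$ is incoherent, $E(h,0,\Phi)=0$ \cite{Liu1}. At a split place,
every element of $I(0,\chi)$ comes from a Schwartz function. Changing the
section at such a place therefore changes the derivative at $0$ by the
value of another incoherent series, which is zero. Thus
\[
 \mathcal E(\Phi)=\partial_sE(1,s,\Phi)|_{s=0}
\]
is well defined, and
\begin{equation}\label{eq:translate}
 \mathcal E(h\Phi)=\partial_sE(h,s,\Phi)|_{s=0}
 \qquad(h\in\U(m,m)(\A_\Sigma)).
\end{equation}
It is a fixed nonzero multiple of $E'(\tau_01_m,0,\Phi)$.

Call $\Phi$ \emph{nonsingular} if every tuple in its support has
nonsingular Gram matrix both at $w_1$ and at $w_2$.

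\begin{theorem}[Li--Zhang, Liu, Garcia--Sankaran]\label{thm:ASW}
There is a constant $c_0\ne0$ with the following property. Let
$\Phi=\Phi_1\otimes\dots\otimes\Phi_m$ be nonsingular, with each
$\Phi_i\in\Sch(\V_f)^\natural$ invariant under $K$. For $t_1,\dots,t_m\in F$
and $\tau\in\mathbb H^d$ with imaginary part $y$,
\begin{equation}\label{eq:ASW}
 \vol(K)\,\wdeg\prod_{i=1}^m\wZ(t_i,y,\Phi_i)q^{t_i}
   =c_0\sum_{T:\ T_{ii}=t_i}E_T'(\tau1_m,0,\Phi).
\end{equation}
\end{theorem}

This is \cite[Theorems~1.3.1 and~1.3.2]{LZ}, with the coefficients grouped
by their diagonals. The degree attached there to $T$ is the $T$-part of
this product of divisors; for diagonal imaginary part, its Green current is
the star product. Nonsingular support removes the singular $T$ on both
sides. It also makes the intersection empty at split places, by (M2) and
\cite[Lemma~2.21]{KR2}. The remaining identity is proved one place at a
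time. At an inert place, rescaling the hermitian form and conjugating
$\U(m,m)$ by a similitude reduce a modular lattice to the self-dual case of
\cite[Theorem~1.2.1]{LZ}; compare \cite[Section~8]{LL1}.

\section{The Albanese cycles and their heights}\label{sec:cycles}

\subsection{Theta one-forms}
For an embedding $\iota:E\to\C$, write $X_\iota$ for the tower of complex
manifolds $X_K\otimes_\iota\C$.

\begin{lemma}[Factorization of the curvature]\label{lem:factor}
There is a $\U(\V_f)$-equivariant map $\theta_\iota$ from $\omega_1$ to
closed one-forms on $X_\iota$, all of one Hodge type, with these properties.
\begin{enumerate}
\item The Kudla--Millson theta form of $\Phi_{\phi,\phi'}$ at $\tau_0$ is a
fixed nonzero multiple of
$\theta_\iota(\phi)\wedge\overline{\theta_\iota(\phi')}$.
\item One has
$j^*\theta^+_\iota(\phi\otimes\phi'')=\theta'(\phi'')\theta_\iota(\phi)$,
where $\theta'$ is the theta distribution of $V'\otimes W_1$, with the
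vacuum at infinity.
\item If $n=m$, then $\theta_\iota(\gamma\phi)=\theta_\iota(\phi)$ for
$\gamma\in\U(W_1)(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The tower $X_\iota$ is uniformized by a global space $V$ with
$V_f\simeq\V_f$, of signature $(n-1,1)$ at $\iota$ and definite elsewhere.
At $\iota$, let $\C[z_1,\dots,z_n]$ and $\C[z_1',\dots,z_n']$ be the Fock
models for $W_1$ and $W_1^-$. Their tensor product is the Fock model of
$\U(1,1)$ based at $\tau_0$. In this model the Kudla--Millson form is a
nonzero multiple of
\[
 \sum_{a,b<n}z_az_b'\,\xi_a\wedge\bar\xi_b
   =\varphi^+\wedge\overline{\varphi^+},
 \qquad\varphi^+=\sum_{a<n}z_a\xi_a,
\]
and $\varphi^+$ is closed \cite{KM,BMM}. Here $(\xi_a)$ is a basis of the
holomorphic or the antiholomorphic cotangent space, according to the sign
of $\iota(\delta)/\sqrt{-1}$. Define $\theta_\iota(\phi)$ as the theta
series of $\varphi^+\otimes\phi$, with the vacuum at the other infinite
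places. It descends to $X_\iota$ by the choice of $\mu$.

The compatibility of \eqref{eq:Wigner} with theta distributions gives (1).
The restriction of $\varphi^+$ to a smaller ball is the product of the
smaller $\varphi^+$ and a vacuum, which gives (2). The group $\U(W_1)$ acts
on $\varphi^+$ by the same character as on the vacuum for signature
$(n,0)$. For $n=m$ this character is trivial, so automorphy gives (3).
\end{proof}

\begin{theorem}[Liu {\cite[Proposition~4.13 and Theorem~4.18]{Liu2}}]
\label{thm:Liu}
For $n\geq3$ and every $\iota$, the space $H^1(X_\iota,\C)$ is a direct sum
of pairwise nonisomorphic irreducible representations of $\U(\V_f)$. Each
is the theta lift of an automorphic character from a skew-hermitian line,
with a splitting character of weight one.

There is an abelian variety $A$ over $E$, with complex multiplication by a
field $M\subset\C$ and Hecke character $\mu|\cdot|^{-1/2}$, such that
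\[
 \Omega=\varinjlim_K\Hom_E(\Alb X_K,A)_\Q\otimes_M\C
\]
is isomorphic to the sum of the summands with splitting character $\mu$.
\end{theorem}

We view $\Omega$ as the summand of $\Hom\otimes_\Q\C$ on which $M$ acts
through its inclusion in $\C$. Let $\alpha_\iota$ be an invariant one-form
spanning the corresponding eigenline in $H^1(A_\iota,\C)$. It has pure
Hodge type. An element of $\Omega$ kills the other eigenlines. Hence
$a\mapsto a^*\alpha_\iota$ is injective on $\Omega$, and by multiplicity one
its image is the sum of the summands with splitting character $\mu$.

Fix one embedding $\iota_0$, and define $a(\phi)\in\Omega$ by
\[
 a(\phi)^*\alpha_{\iota_0}=\theta_{\iota_0}(\phi).
\]
Let $L$ be the Hodge line bundle. We lift $a(\phi)$ to a linear combination
of morphisms $X_K\to A$ by requiring that it kill the zero-cycle
$c_1(L)^{n-1}$ on each geometric component. This lift is defined over $E$
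and is equivariant.

It is the only equivariant lift. Two lifts differ by a map from $\omega_1$
to locally constant morphisms, on which $\SU(\V_f)$ acts trivially. Such a
map is zero, because at an inert place $\omega_1$ is a direct sum of
infinite-dimensional irreducible representations. Uniqueness and
Lemma~\ref{lem:factor}(2) give
\begin{equation}\label{eq:pull-a}
 a^+(\phi\otimes\phi'')\circ j=\theta'(\phi'')\,a(\phi).
\end{equation}

\subsection{Extension to the integral model}

\begin{lemma}\label{lem:good}
The variety $A$ has good reduction over the field of constants of each
connected component of $\calX_K$, and the reduction is ordinary above $S$.
Every morphism $X_K\to A$ extends to a section of the resulting abelian
scheme $\calA$ over $\calX_K$.
\end{lemma}
\begin{proof}
Outside $S$ the character $\mu$ is unramified. Let $E^1$ be the norm-one
torus. The field of constants contains the class field cut out by
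\[
 \A_{E,f}^\times\longrightarrow E^1\backslash E^1(\A_f)/\det K,
 \qquad x\longmapsto x/\bar x.
\]
Let $v$ be a place of $E$ above $S$, and let $x\in\mathcal O_v^\times$ lie in
the kernel. Then $x/\bar x\in\zeta\det K$ for a root of unity $\zeta$. The
level at another place of $S$ forces $\zeta=1$. So $x$ is close to $1$, and
$\mu_v(x)=1$. The criterion of N\'eron--Ogg--Shafarevich gives good
reduction.

Geometrically, $A$ is isogenous to a power of an abelian variety with
complex multiplication by a reflex field of $E$. This is a subfield of $E$,
so the primes below $S$ split completely in it, and the reduction is
ordinary. Finally, rational sections of an abelian scheme over a regular
base extend \cite[Proposition~6.2]{GLL}.
\end{proof}

Fix a polarization $\lambda$ inducing complex conjugation on $M$. Let
$\widehat\calP$ be the rigidified Poincar\'e bundle of $\calA$ with its
canonical metric. Formula \eqref{eq:Theta} now defines
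$\wT(\Phi)\in\widehat\Pic(\calX_K)_\C$ for $\Phi\in\Sch(\V_f)^\natural$; the
bar in that formula conjugates the coefficients. The generic fiber
$\Theta(\Phi)$ and the curvature are defined for all $\Phi$. The Riemann
form of $\lambda$ pairs each eigenline with its conjugate. Therefore the
curvature of $\wT(\Phi_{\phi,\phi'})$ at $\iota$ is a fixed nonzero multiple
of
\begin{equation}\label{eq:curv}
 a(\phi)^*\alpha_\iota\wedge\overline{a(\phi')^*\alpha_\iota}.
\end{equation}

\subsection{The Beilinson--Bloch pairing}
In this subsection $n=m$. Let $\mathcal Y$ be the $m$-th fiber power of the
dual of $\calA$. It is a regular projective model of $X_K\times B^m$ over
$k$. For $\phi\in\omega^\natural$, formula \eqref{eq:cycle} with
$\widehat\calP$ in place of $\calP$ defines an arithmetic class
$\widehat c(\phi)$ on $\mathcal Y$.

\begin{proposition}[Flatness at every place]\label{prop:flat}
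The class $\widehat c(\phi)$ has zero curvature. Its restriction to every
closed fiber has zero $\ell$-adic cohomology class, for $\ell$ prime to the
characteristic. In particular, $c(\phi)$ is homologically trivial.
\end{proposition}
\begin{proof}
We may take $\phi=\phi_1\otimes\dots\otimes\phi_m$. The class of $\calP$ is
the identity tensor in $H^1(A)\otimes H^1(B)$, and $a(\phi_i)$ kills all
eigenlines but one. So the curvature of $\widehat c(\phi)$ at $\iota$ is
divisible by
\[
 z_1\wedge\dots\wedge z_m,\qquad z_i=a(\phi_i)^*\alpha_\iota .
\]
These are $m$ one-forms of the same Hodge type on a manifold of complex
dimension $m-1$. Their product is zero.

Fix an isomorphism $\C\simeq\overline\Q_\ell$. Let $\calX_s$ be the fiber
over a closed point of the ring of constants, with residue field of order
$q$. In the same way, it suffices to show that
$z=z_1\cup\dots\cup z_m$ vanishes in $H^m(\calX_{\bar s},\overline\Q_\ell)$,
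where the $z_i$ now come from the $\ell$-adic eigenline. Outside $S$ this
follows from the complex case by smooth and proper base change.

Suppose that $s$ lies above $S$. The Frobenius endomorphism of the
reduction of $A$ is an element $\pi\in M$, and Frobenius multiplies $z$ by
$\pi^m$. By ordinarity, $\pi$ is a unit at some prime dividing $q$. Hence
$\pi^m/q$ is not an algebraic integer. On the other hand, $\calX_s$ is
proper of dimension $m-1$, so all Frobenius eigenvalues on its $H^m$ are
divisible by $q$ \cite{Del}. Thus $z=0$.
\end{proof}

Let $r=\dim B$. Choose a symmetric ample line bundle $H$ on $B$ whose
polarization is proportional to $\lambda^{-1}$. Let $\widehat H_i$ be the
pullback, from the $i$-th factor, of its canonical metrized extension. Put
\begin{equation}\label{eq:pairing}
 \langle c(\phi),c(\phi')\rangle
 =\vol(K)\,\wdeg\Bigl(\widehat c(\phi)\cdot\overline{\widehat c(\phi')}
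     \cdot\prod_{i=1}^m\widehat H_i^{\,r-1}\Bigr).
\end{equation}
By Proposition~\ref{prop:flat}, this is the height pairing \cite{Bei} of
$c(\phi)$ with $\overline{c(\phi')}\prod H_i^{r-1}$, multiplied by
$\vol(K)$. It depends only on the classes in the Chow group of the generic
fiber. Indeed, an arithmetic class with trivial generic fiber is a sum of
vertical cycles and a differential form. Both pair to zero with a class
having the properties of the proposition.

Define a linear functional $P$ on $\Sch(\V_f^m)^\natural$ by
\[
 P(\Phi_1\otimes\dots\otimes\Phi_m)
   =\vol(K)\,\wdeg\prod_{i=1}^m\wT(\Phi_i).
\]

\begin{lemma}[Integration over the abelian factors]\label{lem:push}
There is a constant $c_1\ne0$ such that
$\langle c(\phi),c(\phi')\rangle=c_1^m\,P(\Phi_{\phi,\phi'})$ for all
$\phi,\phi'\in\omega^\natural$.
\end{lemma}
\begin{proof}
Work over the ring of constants. Form the Deligne pairing along $B$,
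\[
 \widehat N=\langle p_{13}^*\widehat\calP,\ p_{23}^*\widehat\calP,\
       \widehat H,\dots,\widehat H\rangle,
\]
with $r-1$ copies of $\widehat H$. It is a metrized line bundle on the model
of $A\times A$, additive in each variable because $\widehat\calP$ is. Its
generic cohomology class is the pairing
$(\beta,\beta')\mapsto\pm\int_B\beta\beta'H^{r-1}$ on $H^1(B)$. By the choice
of $H$, this is a nonzero multiple $c_1$ of the class of
$(1\times\lambda)^*\calP$.

The difference $\widehat N-c_1(1\times\lambda)^*\widehat\calP$ is multiplied
by $4$ under $[2]^*$. Its generic fiber lies in $\Pic^0$, so it is also
multiplied by $2$, and is zero. What remains consists of smooth fibers and a
bounded function, and cannot be multiplied by $4$ unless it is zero. Hence
$\widehat N=c_1(1\times\lambda)^*\widehat\calP$. Pull this identity back by
$(a(\phi_i),\overline{a(\phi_i')})$, and apply the projection formula to the
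$m$ factors of $\mathcal Y$ in turn.
\end{proof}

\section{The CM value of the arithmetic theta series}\label{sec:CM}

We first prove the identity on the larger variety $X^+$. There the Picard
variety can be excluded by Satake parameters, and two involutions remove
the vertical and constant terms. In the first two subsections $n=m+2\geq5$,
and we omit the superscript $+$.

\subsection{The generic fiber and the curvature}
For $\Phi\in\Sch(\V_f)$, the series
\[
 Z(\tau,\Phi)=-\Phi(0)L+\sum_{t\gg0}Z(t,\Phi)q^t
\]
takes values in $\Pic(X_K)_\C$, which has finite dimension by the theorems
of Mordell--Weil and N\'eron--Severi. It is a holomorphic modular form
\cite[I, Theorem~3.5]{Liu1}, and so converges absolutely. Its cohomology
class is that of the Kudla--Millson theta form. By
Lemma~\ref{lem:factor}(1) and \eqref{eq:curv}, there is a constant
$\kappa_1\ne0$ such that, at $\iota_0$, this form at $\tau_0$ is the
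curvature of $\kappa_1\wT(\Phi)$.

\begin{lemma}[The generic class]\label{lem:generic}
One has $Z(\tau_0,\Phi)=\kappa_1\Theta(\Phi)$ in $\Pic(X_K)_\C$ for every
$\Phi\in\Sch(\V_f)$.
\end{lemma}
\begin{proof}
The difference is an equivariant map from $\Sch(\V_f)$ to
$\varinjlim\Pic^0(X_K)_\C$. At each level, the Hecke algebra acts on
$\Pic^0$ through its image in the endomorphisms of $H^1$, and this image is
semisimple. The target is therefore a direct sum of representations
occurring in Theorem~\ref{thm:Liu}. If the map were nonzero, one of them
would be a quotient of $\Sch(\V_f)$.

Consider that representation at an unramified split place of norm $q$. As a
lift from a line, it is induced from a unitary character of
$\GL_{n-1}\times\GL_1$. Since $n$ is odd, its Satake parameters have absolute
values $q^u$, with $u=0$ or $u\in\frac12+\mathbb Z$. As a quotient of
$\Sch(\V_v)$, it is a lift from $\GL_2$, so one of its parameters has
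absolute value $q^{(n-3)/2}$ \cite{Min}. But $(n-3)/2$ is a positive
integer. This is a contradiction.
\end{proof}

\begin{lemma}[The curvature at every place]\label{lem:curvature}
For every $\iota$ and every $\Phi$, the Kudla--Millson theta form at
$\tau_0$ equals the curvature of $\kappa_1\wT(\Phi)$.
\end{lemma}
\begin{proof}
Both $\theta_\iota$ and $\phi\mapsto a(\phi)^*\alpha_\iota$ are equivariant
maps from $\omega_1$ to harmonic one-forms. The irreducible quotients of
$\omega_1$ occur with multiplicity one and are indexed by their central
characters $\nu$. For each one that occurs in $H^1(X_\iota,\C)$, fix a map
$z_\nu$ onto it. By Theorem~\ref{thm:Liu}, both of our maps are linear
combinations of the $z_\nu$. The difference of the two forms in question,
for $\Phi=\Phi_{\phi,\phi'}$, is thus
\[
 \sum_{\nu,\nu'}c_{\nu\nu'}\,z_\nu(\phi)\wedge\overline{z_{\nu'}(\phi')},
\]
with constants $c_{\nu\nu'}$ and finitely many nonzero terms. It is exact by
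Lemma~\ref{lem:generic}. The map $(z_\nu)_\nu$ is onto the direct sum, so
each term is exact separately.

Suppose that $c_{\nu\nu'}\ne0$. Then $z\wedge\bar z'$ is exact for all $z$
in the image of $z_\nu$ and all $z'$ in the image of $z_{\nu'}$. Multiply by
$\bar z\wedge z'$ and by the $(n-3)$-rd power of the K\"ahler form, and
integrate. Since $z$ and $z'$ have the same Hodge type, the integral is a
nonzero multiple of $\|z\wedge z'\|^2$. Hence $z\wedge z'=0$ identically.

The points of the ball defined by $E$-rational negative lines are dense.
Choose one at which neither space of forms vanishes. Each space is stable
under $\U(V)(F)$, and the rational stabilizer of the point is dense in
$\U(n-1)\times\U(1)$. So the values of each space span the whole cotangent
space of the given type. This has dimension $n-1\geq2$, which contradicts
$z\wedge z'=0$.
\end{proof}

\subsection{Vertical components and constants}
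For $i=1,2$, let $\epsilon_i$ be the element which is $(1,-1)$ on
$\V_{w_i}\oplus V'_{w_i}$ and trivial at the other places. It has
determinant one and stabilizes the lattice. By (M1), $\epsilon_1$ and
$\epsilon_2$ act on the integral model as commuting involutions.

\begin{proposition}[The identity for odd data]\label{prop:odd}
Let $\Psi\in\Sch(\V_f^+)^\natural$ satisfy
$\epsilon_1\Psi=\epsilon_2\Psi=-\Psi$. Then
\[
 \sum_t\wZ(t,y_0,\Psi)q_0^t=\kappa_1\wT(\Psi)
\]
in $\widehat\Pic(\calX^+_K)_\C$, and the series converges absolutely.
\end{proposition}
\begin{proof}
Oddness gives $\Psi(0)=0$. For an arithmetic class $x$, let $[x]$ be the
pair consisting of its generic class and its curvature. The classes with
$[x]=0$ are spanned by vertical prime divisors and locally constant
functions. By (M3), each of these is fixed by $\epsilon_1$ or by
$\epsilon_2$, since $w_1$ and $w_2$ have different residue characteristics.
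They are therefore killed by the projector
\[
 \Pi=\tfrac14(1-\epsilon_1)(1-\epsilon_2).
\]

Choose a linear section $\rho$ of $x\mapsto[x]$ as follows. Lift a basis of
the Picard group of the generic fiber. Then correct the curvature by the
mean-zero solution of the $dd^c$-equation. This section is continuous in
the $C^\infty$ topology. If $\Pi x=x$, then $x=\Pi\rho[x]$, because
$\Pi$ kills $x-\rho[x]$.

The classes $\wZ(t,y_0,\Psi)$ and $\wT(\Psi)$ depend equivariantly on
$\Psi$, so they are fixed by $\Pi$. The Fourier series of the
Kudla--Millson theta form converges absolutely in $C^\infty$. By
Lemmas~\ref{lem:generic} and~\ref{lem:curvature},
\[
 \sum_t[\wZ(t,y_0,\Psi)]\,q_0^t=\kappa_1[\wT(\Psi)],
\]
with absolute convergence. Apply $\Pi\rho$.
\end{proof}

\subsection{Restriction to rank \texorpdfstring{$m$}{m}}\label{subsec:descent}

\begin{proof}[Proof of Theorem~\ref{thm:CM}]
For $\Phi'\in\Sch(V'_f)^\natural$ put
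\[
 \vartheta(\tau)=\sum_{x'\in V'}\Phi'(x')q^{(x',x')}.
\]
We choose $\Phi'$ odd at $w_1$ and odd at $w_2$, with
$\vartheta(\tau_0)\ne0$. To do so, take a nonzero $x_1\in V'$ lying in every
$\Lambda'_v$. At $w_1$ and $w_2$ take odd functions with value one at $x_1$.
At a third place of $\Sigma$ take the characteristic function of a
neighborhood of $x_1$. As this neighborhood shrinks, dominated convergence
shows that $\vartheta(\tau_0)$ tends to $q_0^{(x_1,x_1)}\ne0$.

Proposition~\ref{prop:odd} applies to $\Psi=\Phi\otimes\Phi'$. We pull it
back by $j$. The number $\theta'(\phi'')\overline{\theta'(\phi''')}$ is a
fixed nonzero multiple of the value at $\tau_0$ of the theta series of
$\Phi_{\phi'',\phi'''}$. Hence \eqref{eq:pull-a} and linearity give
\[
 j^*\wT^+(\Phi\otimes\Phi')=\kappa_2\,\vartheta(\tau_0)\,\wT(\Phi)
\]
with a constant $\kappa_2\ne0$. It remains to check that
\begin{equation}\label{eq:pull-Z}
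 j^*\wZ^+(t,y_0,\Phi\otimes\Phi')
   =\sum_{x'\in V'}\Phi'(x')\,\wZ\bigl(t-(x',x'),y_0,\Phi\bigr).
\end{equation}

Write a vector in the support as $x+x'$. The hypothesis on $\Phi$ gives
$x\ne0$. On the smaller ball, the divisor and the Green function of $x+x'$
are those of $x$. This proves \eqref{eq:pull-Z} on the complex fibers.
Almost all of its terms are smooth functions, and they form a tail of the
series defining the Green function on $X^+$, so they converge absolutely in
$C^\infty$.

The right side of \eqref{eq:pull-Z} is horizontal by definition. Suppose
that the left side contained a component of a fiber. By (M2), its generic
point would carry a special quasi-homomorphism for $\V^+$. The component of
this quasi-homomorphism in $\V$ is nonzero, as one sees at whichever of
$w_1,w_2$ is prime to the characteristic. This contradicts (M2) for $\V$.
So the left side is horizontal too, and \eqref{eq:pull-Z} holds.

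The right side of \eqref{eq:pull-Z} is the $t$-th coefficient of
$\vartheta\widehat\phi$. The theorem follows, with
$\kappa=\kappa_1\kappa_2$.
\end{proof}

\section{Comparison with the Eisenstein derivative}\label{sec:doubling}

\subsection{Nonsingular data}

\begin{proposition}[The product of N\'eron--Tate classes]\label{prop:product}
There is a constant $c_2\ne0$ such that $P(\Phi)=c_2\,\mathcal E(\Phi)$ for
every nonsingular $\Phi\in\Sch(\V_f^m)^\natural$.
\end{proposition}
\begin{proof}
Nonsingularity is an open condition on tuples. By partitioning the support
into small boxes, we may assume that $\Phi=\Phi_1\otimes\dots\otimes\Phi_m$
is a nonzero pure tensor. Each $\Phi_i$ then satisfies the hypothesis of
Theorem~\ref{thm:CM}. Let $\widehat Y_i(t)$ be the class \eqref{eq:pull-Z}
for $\Phi_i$. Expanding and applying Theorem~\ref{thm:ASW}, we obtain
\[
 \vol(K)\,\wdeg\prod_{i=1}^m\widehat Y_i(t_i)q_0^{t_i}
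 =c_0\sum_{x_1',\dots,x_m'}\ \prod_{i=1}^m\Phi'(x_i')q_0^{(x_i',x_i')}
   \sum_{T:\ T_{ii}=t_i-(x_i',x_i')}E_T'(\tau_01_m,0,\Phi).
\]
Sum over $t_1,\dots,t_m$. By Theorem~\ref{thm:CM}, the left side converges to
$\kappa^m\vartheta(\tau_0)^mP(\Phi)$. The theta series and the Fourier series
of the Eisenstein derivative converge absolutely. So the right side
converges to $c_0\vartheta(\tau_0)^mE'(\tau_01_m,0,\Phi)$. Cancel
$\vartheta(\tau_0)^m$.
\end{proof}

\subsection{From nonsingular data to the doubling identity}
\label{subsec:proof-doubling}
The function $\Phi_{\phi,\phi}$ is not nonsingular for $\phi\ne0$, since its
value at zero is $\|\phi\|^2$. We overcome this by moving the second vector
with a rational element of the center of $G$.

At $w\in\Sigma$, the two idempotents of $E_w$ polarize $\V_w\otimes W$ and
identify $\omega_w$ with $\Sch(M_m(F_w))$. The groups $G(F_w)$ and $\U(\V_w)$
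act by unitarily normalized left and right translation, up to unitary
characters. A tuple in $\V_w^m$ is a pair $(u,v)$ of square matrices, with
Gram matrix proportional to $uv$. After rescaling the coordinates,
\begin{equation}\label{eq:split}
 |\Phi_{\phi,\phi'}(u,v)|
 =\Bigl|\int_{M_m(F_w)}\phi(x+u)\overline{\phi'(x)}\,\psi_w(\tr xv)\,dx\Bigr|.
\end{equation}

\begin{lemma}[Dilation]\label{lem:dilation}
For $\phi,\phi'\in\omega^{\rm reg}$ there is a scalar $\gamma\in G(F)$, which
is a unit outside $\{w_1,w_2\}$, such that $\Phi_{\phi,\gamma\phi'}$ is
nonsingular.
\end{lemma}
\begin{proof}
Consider first local vectors at $w\in\{w_1,w_2\}$. Replace $\phi'(x)$ by
$\phi'(x/\beta)$, where $|\beta|_w$ is small. The new support is so small that
$\phi(x+u)=\phi(u)$ on it. Hence \eqref{eq:split} becomes a constant times
\[
 |\phi(u)|\cdot|\widehat{\phi'}(-\beta v)|.
\]
By the definition of $\omega^{\rm reg}$, this vanishes unless $u$ and $v$
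are both invertible. Only finitely many local vectors occur in $\phi$ and
$\phi'$, so one bound on $|\beta|_w$ serves for all of them.

Let $\varpi_i\in E$ generate a power of one prime above $w_i$. Put
$\gamma=\prod_{i=1}^2(\varpi_i/\bar\varpi_i)^{\pm N}$. For suitable signs and
large $N$, this element acts by such a dilation at both places.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
The first assertion is Proposition~\ref{prop:flat}. Take $\gamma$ as in
Lemma~\ref{lem:dilation}. By Lemma~\ref{lem:factor}(3), one has
$c(\gamma\phi')=c(\phi')$.

The function $\chi(\det g')^{-1}E(i(g,g'),s,\Phi_{\phi,\phi'})$ is left
invariant under $G(F)^2$. By the choice of $\delta$ and of the sections, it
is right invariant under $G(F_\infty)^2$ and under $G(\mathcal O_v)^2$ for
$v\notin\Sigma$. Together with \eqref{eq:equiv} and \eqref{eq:translate},
this gives $\mathcal E(\Phi_{\phi,\gamma\phi'})=\mathcal E(\Phi_{\phi,\phi'})$.

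Lemma~\ref{lem:push} and Proposition~\ref{prop:product} now show that
\[
 \langle c(\phi),c(\phi')\rangle
  =c_1^mP(\Phi_{\phi,\gamma\phi'})
  =c_1^mc_2\,\mathcal E(\Phi_{\phi,\gamma\phi'})
  =c_1^mc_2\,\mathcal E(\Phi_{\phi,\phi'}).
\]
Apply this to $g\phi$ and $g'\phi'$, which also lie in $\omega^{\rm reg}$,
and use \eqref{eq:equiv} and \eqref{eq:translate} again. This proves
\eqref{eq:doubling} with $C=c_1^mc_2$.
\end{proof}

\subsection{The spectral projection}\label{subsec:spectral}
We first justify the choice of representatives in the definition of
$\widehat\theta$. Since $E/\Q$ is Galois, every ray class of $E$ contains a
prime above $\Sigma$. The map $x\mapsto x/\bar x$ is onto $E^1(\A_f)$. Hence
$\det G(\A_\Sigma)$ maps onto $E^1\backslash E^1(\A_f)/\det K_G$. Strong
approximation for the special unitary group then gives
$G(\A_f)=G(F)G(\A_\Sigma)K_G$.

\begin{lemma}[Test vectors]\label{lem:test}
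Suppose that $\sigma$, $\chi$ and $\mu$ are unramified at $w_1$ and $w_2$.
Let $f\in\sigma$ be nonzero, factorizable, and spherical at every place
where $\sigma$ is unramified. There is a factorizable
$\phi\in\omega^{\rm reg}$ such that $\prod_vZ_v^\natural\ne0$ for
$(f',\phi')=(f,\phi)$.
\end{lemma}
\begin{proof}
At a place of $\Sigma$ where $\sigma$, $\chi$ or $\mu$ ramifies, take the
characteristic function of a small compact open subgroup of $\GL_m$. The
matrix coefficient of $\phi_v$ is a positive multiple of that same function,
so the local integral is positive. At the other places outside
$\{w_1,w_2\}$, take the lattice vector.

Let $w\in\{w_1,w_2\}$ have norm $q$. In suitable coordinates the lattice
vector is $\phi^0=1_{M_m(\mathcal O_w)}$, which is its own Fourier transform.
By Tamagawa's identity \cite{Tam}, a spherical Hecke operator $t^+$ with
Satake transform $\prod_i(1-q^{-1/2}\alpha_i)$ sends $\phi^0$ to
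$1_{\GL_m(\mathcal O_w)}$. Here the action is normalized to be unitary. Let
$t^-$ be the operator obtained by inverting the $\alpha_i$. The Fourier
transform interchanges $t^+$ and $t^-$. Thus $\phi_w=t^+t^-\phi^0$ is
supported in $\GL_m(F_w)$ and is its own Fourier transform. For this vector,
\[
 Z_w^\natural=(f_w,f_w)\prod_{i=1}^m
   \bigl|(1-q^{-1/2}\alpha_i)(1-q^{-1/2}\alpha_i^{-1})\bigr|^2,
\]
where the $\alpha_i$ are the parameters of a unitary twist of $\sigma_w$.
They have absolute value one, so the product is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inner}]
By Theorem~\ref{thm:doubling}, the left side of \eqref{eq:inner} equals
$C\,D'(0)$, where
\[
 D(s)=\int_{(G(F)\backslash G(\A_f))^2}
   E\bigl(i(g,g'),s,\Phi_{\phi,\phi'}\bigr)\,f(g)\overline{f'(g')}\,
   \chi(\det g')^{-1}\,dg\,dg' .
\]
This integral is a finite sum and does not involve the representatives.
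Since $W$ is anisotropic, $G(F)\times1$ acts simply transitively on the
rational maximal isotropic subspaces of $W\oplus W^-$. Write
$\Phi(h,s)$ for the section. For large $\operatorname{Re}s$, unfolding gives
\[
 D(s)=\int_{G(\A_f)}\Phi\bigl(i(g,1),s\bigr)\,(gf,f')\,dg .
\]
The unramified calculation of the doubling method \cite{GPSR,Li} yields
\begin{equation}\label{eq:Euler}
 D(s)=\frac{L(s+\frac12,\sigma\times\chi)}{b(s)}
        \prod_{v<\infty}Z_v^\natural(s),
\end{equation}
where $Z_v^\natural(s)$ is the local integral divided by
$L_v(s+\frac12)/b_v(s)$. Since $\sigma_v$ is tempered, the local integral
converges near $s=0$. There $\Phi_v(i(g,1),0)=(g\phi_v,\phi_v')$, so
$Z_v^\natural(0)=Z_v^\natural$.

The function $D$ is holomorphic at zero, and $D(0)=0$ by incoherence.
Apply \eqref{eq:Euler} to the data of Lemma~\ref{lem:test}, for any
admissible pair of auxiliary places. It shows that $L(s,\sigma\times\chi)$
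is holomorphic at $\frac12$ and vanishes there. Differentiating
\eqref{eq:Euler} for the given data now proves \eqref{eq:inner}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BB}]
Choose $w_1,w_2,f,\phi$ as in Lemma~\ref{lem:test}, and put
$z=\widehat\theta(f,\phi)$. Then $\langle z,z\rangle\ne0$ by
\eqref{eq:inner}.

Let $t$ be a spherical Hecke operator of $\U(\V)$, supported at places of
$\Sigma$ where $K$, $\phi$ and $f$ are unramified and the $g_j$ are trivial.
By equivariance of $c$, one has $tz=\widehat\theta(f,t\phi)$. On the
bi-invariant function $\phi^0$, the operator $t$ acts as a spherical Hecke
operator of $G$. It therefore multiplies the local integrals by a scalar
$\lambda_\sigma(t)$. This is the Hecke character of the local theta lift,
and its kernel is $\mathfrak m_\sigma$. Hence
\[
 \langle tz,z\rangle=\lambda_\sigma(t)\langle z,z\rangle .
\]
No $t\notin\mathfrak m_\sigma$ kills $z$, so $z$ is nonzero in the
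localization.
\end{proof}

\subsection{Scope of the formulas}
The unramifiedness hypotheses outside $\Sigma$ are those under which we use
smooth models and Theorem~\ref{thm:ASW}. Under them a totally positive space
of even rank is coherent, which is why the rank is odd. Ramification at
nonsplit places is not treated, and neither is Liu's conjecture for
signature $(r+1,r)$.

The lift $\widehat\theta(f,\phi)$ is shown to be independent of the
representatives only modulo the kernel of the height pairing on
$c(\omega^{\rm reg})$. We do not prove independence in the Chow group
itself, and Corollary~\ref{cor:BB} does not need it. The constant $C$
depends on the polarization and on the normalization of $\alpha_{\iota_0}$,
and we have not evaluated it. The formula gives neither the sign of
$L'(\frac12,\sigma\times\chi)$ nor an upper bound for the rank of the Chow
group.

\end{document}
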